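\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\let\epsilon\varepsilon
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\fac}{\mathrm{fac}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

\title[Transference characterizes amenability]{Transference from Schur to Fourier multipliers on non-commutative $L_p$-spaces characterizes amenability}
\author{Claude}
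\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a discrete group or an almost connected unimodular group, and let $1<p<\infty$, $p\neq2$. We prove that $G$ is amenable if and only if every completely bounded Herz-Schur multiplier on $S_p(L_2(G))$ is a completely bounded Fourier multiplier on $L_p(\cL G)$. For discrete groups this settles a problem left open by Gonz\'alez-P\'erez, Parcet, P\'erez Garc\'ia and Wang, who treated groups containing a non-abelian free group. We also solve the multilinear problem for discrete groups. For two explicit families of exponents transference holds on every group, and for all other exponents it is equivalent to amenability.
\end{abstract}

\maketitle

\section{Introduction}

Schur multipliers are a standard tool for estimating Fourier multipliers on the non-commutative $L_p$-spaces of a group von Neumann algebra. They can be cut and restricted in ways that ignore the group structure, so it is useful to know when a bound for a Schur multiplier carries over to the Fourier side.

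Let $G$ be a locally compact unimodular group, let $\phi\in C_b(G)$ and put $\widetilde\phi(s,t)=\phi(st^{-1})$. Write $\|\phi\|_F$ for the completely bounded norm of the Fourier multiplier $T_\phi$ on $L_p(\cL G)$, and $\|\phi\|_S$ for that of the Schur multiplier $M_{\widetilde\phi}$ on $S_p(L_2(G))$. For $p=\infty$ these norms agree, by Bo\.zejko and Fendler \cite{BF}. For general $p$, Neuwirth and Ricard \cite{NR} and Caspers and de la Salle \cite{CS} proved that $\|\phi\|_S\le\|\ph i\|_F$, with equality if $G$ is amenable. Caspers, Krishnaswamy-Usha and Vos \cite{CKV} extended both statements to multilinear multipliers, and Vos \cite{Vos} removed the unimodularity assumption.

All these results use amenability to pass from Schur to Fourier multipliers. Gonz\'alez-P\'erez, Parcet, P\'erez Garc\'ia and Wang \cite{GPPW} recently showed that some assumption is needed. For $1<p<\infty$, $p\ne2$, they disproved transference for discrete groups containing a non-abelian free group, for $\mathrm{PGL}_2$ over the $\ell$-adic fields, and for $\mathrm{PSL}_2(\R)$. Arhancet \cite{Arh} gave quantitative versions for free groups. These examples rest on radial multipliers on trees, and the question whether transference implies amenability is stated as open in \cite{GPPW}. Our first main result answers it.

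\begin{theoremx}\label{A}
Let $G$ be a discrete group or an almost connected unimodular locally compact group. Let $1<p<\infty$, $p\neq2$. The following are equivalent:
\begin{enumerate}[(i)]
\item $G$ is amenable.
\item $\|\phi\|_F\le\|\phi\|_S$ for every $\phi\in C_b(G)$.
\item Every $\phi\in C_0(G)$ with $\|\phi\|_S<\infty$ satisfies $\|\phi\|_F<\infty$.
\end{enumerate}
\end{theoremx}

The new implication is (iii)$\Rightarrow$(i). It applies to non-amenable groups without free subgroups, such as free Burnside groups of large odd exponent, and to all non-compact connected semisimple Lie groups.

Now let $1\le p,p_1,\dots,p_n\le\infty$ with $p^{-1}=\sum_ip_i^{-1}$. For $\phi\in C_b(G^{\times n})$ let $\|\phi\|_F$ and $\|\phi\|_S$ be the $(p_1,\dots,p_n)$-multiplicatively bounded norms of \cite{CKV}, which are recalled below. We say that \emph{transference holds} if $\|\phi\|_S<\infty$ implies $\|\phi\|_F<\infty$. We call the exponents \emph{exceptional} if $(p_1,\dots,p_n,p')$ is a cyclic permutation of $(1,\infty,\dots,\infty)$ or of $(2,2,\infty,\dots,\infty)$.

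\begin{theoremx}\label{B}
Let $G$ be a discrete group.
\begin{enumerate}[(i)]
\item If the exponents are exceptional, then $\|\phi\|_F=\|\phi\|_S$ for every $\phi$.
\item Otherwise transference holds if and only if $G$ is amenable.
\end{enumerate}
The equivalence in \textup{(ii)} also holds for almost connected unimodular groups, provided that some $p_i$ lies outside $\{1,2,\infty\}$.
\end{theoremx}

The last condition is met whenever $1<p,p_1,\dots,p_n<\infty$, apart from the case $n=1$, $p=2$. So for these groups amenability is necessary in the multiplicatively bounded part of \cite[Theorem B]{CKV}, throughout its non-trivial range.

The idea of the proof is as follows. A non-amenable group carries a height function for which almost all steps from any given point go down. We construct symbols $\phi_0,\dots,\phi_D$ attached to paths of length $D$. As a Schur multiplier, $\phi_k$ is negligible except on the paths whose highest point is reached at time $k$. A path has only one such time, so $\sum_k\phi_k$ has about the same Schur norm as one summand. On the Fourier side a single element is almost extremal for all $\phi_k$, and its images are almost disjoint. This gains a factor $D^{1/p}$.

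Several ingredients are classical. Non-invariant splitting of a Herz-Schur symbol is the technique of Littlewood functions, see \cite{Pis95}. Coding a matrix on a product set $\{a_ib_j\}$ appears in \cite[Chapter 8]{Pis98} and \cite{NR}. We also use Buchholz's form of Haagerup's inequality \cite{Buc} and Pisier's inequality for $p$-orthogonal sums \cite{Pis00}, iterated as in \cite{Par}.

Two limitations should be noted. We do not decide the problem for all locally compact groups; for instance, general non-discrete totally disconnected groups are not covered. Also, our Fourier multipliers are only shown not to be completely bounded, whereas those of \cite{GPPW} are not even bounded.

Section \ref{S2} contains preliminaries, and Section \ref{S3} the estimates common to all cases. Discrete groups are treated in Section \ref{S4} and connected groups in Section \ref{S5}, where the proof of Theorem \ref{A} is completed. Theorem \ref{B} is proved in Section \ref{S6}.

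\section{Preliminaries}\label{S2}

\subsection{Notational conventions}
$E_{ij}$ denotes a matrix unit, $\Tr$ the unnormalized trace, $\lambda$ the left regular representation and $\Z_q$ the cyclic group of order $q$. The Haar measure of $V\subseteq G$ is $|V|$. Entrywise products are written $\Theta\circ X$. For $2\le r\le\infty$ we put
\[
\gamma(r)=\tfrac12-\tfrac1r .
\]

\subsection{Multipliers and their norms}
For $\phi\in C_b(G^{\times n})$ put $\widetilde\phi(s_0,\dots,s_n)=\phi(s_0s_1^{-1},\dots,s_{n-1}s_n^{-1})$ and
\begin{align*}
T_\phi(\lambda(f_1),\dots,\lambda(f_n))&=\int\phi(t_1,\dots,t_n)f_1(t_1)\cdots f_n(t_n)\lambda(t_1\cdots t_n)\,dt_1\cdots dt_n,\\
M_{\widetilde\phi}(X_1,\dots,X_n)(s_0,s_n)&=\int\widetilde\phi(s_0,\dots,s_n)X_1(s_0,s_1)\cdots X_n(s_{n-1},s_n)\,ds_1\cdots ds_{n-1}.
\end{align*}
The same formulas make sense for $M_N$-valued functions and kernels. Then $\|\phi\|_F$ is the supremum over $N$ of the norm of $T_\phi$ from $\prod_iL_{p_i}(M_N\otimes\cL G)$ to $L_p(M_N\otimes\cL G)$. The norm $\|\phi\|_S$ is defined likewise with Schatten classes. At an infinite exponent one uses $C^*_\lambda(G)$ and the compact operators respectively. For $n=1$ these are the completely bounded norms \cite{Pis98}. If $G$ is amenable, then $\|\phi\|_F\le\|\phi\|_S$ for all exponents \cite[Theorem B]{Vos}.

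By \cite[Theorem 2.2]{CKV}, $\|\phi\|_S$ is the supremum of the corresponding norms over the finite subsets of $G$. Thus in Schur estimates $G$ is just a set. A \emph{matrix} will be a finitely supported function $G\times G\to M_N$, and no constant will depend on its support or on $N$.

\begin{lemma}\label{UB}
Suppose that $\|\phi_j\|_S\le1$ and $j\le\|\phi_j\|_F<\infty$ for $j\ge1$. Then there is $(t_j)\in\ell_1$ such that $\phi=\sum_jt_j\phi_j$ has $\|\phi\|_S<\infty$ and $\|\phi\|_F=\infty$.
\end{lemma}

\begin{proof}
The series converges uniformly, since $\|\cdot\|_\infty\le\|\cdot\|_S$. Evaluating $T_\phi$ on normalized elements with compactly supported coefficients, and pairing with another such element, gives a family of continuous functionals of $(t_j)\in\ell_1$. This family is unbounded in norm, so the Banach-Steinhaus theorem applies.
\end{proof}

\subsection{Factorization of symbols}
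For a function $\kappa$ of two variables let $\|\kappa\|_\fac$ be the least value of $\sup_x\|\xi_x\|\sup_y\|\xi'_y\|$ over all Hilbert space representations $\kappa(x,y)=\langle\xi_x,\xi'_y\rangle$. This norm is submultiplicative and does not increase under restriction. Moreover $\|\kappa\circ X\|_\infty\le\|\kappa\|_\fac\|X\|_\infty$ for operator matrices $X$. If $|\kappa|\le1$ and $\kappa$ has at most $q$ different rows, then $\|\kappa\|_\fac\le\sqrt q$.

\subsection{Free sums and $p$-orthogonal sums}
Let $F$ be the free group on the disjoint union of finite sets $A_1,\dots,A_\ell$. Let $Y=(Y_w)$ be a family of finite rank operators indexed by the words $w\in A_1\times\dots\times A_\ell\subseteq F$. For $0\le c\le\ell$ write $w=uv$ with $u$ of length $c$; we call this \emph{the cut $c$}. Put
\[
L(Y)=\sum_wY_w\otimes\lambda_F(w),\qquad H_c(Y)=[Y_{uv}]_{u,v}.
\]

\begin{lemma}\label{free}
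We have $\|L(Y)\|_\infty\le\sum_c\|H_c(Y)\|_\infty$. Both $\|L(Y)L(Y')^*\|_2^2$ and $\|L(Y)^*L(Y')\|_2^2$ are at most $\sum_c\|H_c(Y)\|_4^2\|H_c(Y')\|_4^2$.
\end{lemma}

\begin{proof}
The first inequality is from \cite{Buc}. Let $P_a$ project onto the reduced words starting with $a$. For a generator $a$ we have $\lambda_F(a)=l_a+r_a$, where $l_a=P_a\lambda_F(a)$ and $r_a=\lambda_F(a)P_{a^{-1}}$. Since $r_al_b=0$, we get $\lambda_F(w)=\sum_cl_ur_v$. At each cut $\sum_ul_ul_u^*\le1$ and $\sum_vr_v^*r_v\le1$, which gives the inequality.

The coefficient of $L(Y)L(Y')^*$ at a reduced word $u(u')^{-1}$, with $u,u'$ of length $c$, is the $(u,u')$ entry of $H_c(Y)H_c(Y')^*$. Now apply H\"older's inequality. The other product is handled symmetrically.
\end{proof}

We also use the following result of Pisier \cite[(0.1) and Theorem 3.1]{Pis00}. Let $m\ge2$, and let $(d_i)$ be a finite family in a matrix algebra such that $\Tr(d_{i_1}^*d_{i_2}\cdots d_{i_{2m-1}}^*d_{i_{2m}})=0$ whenever $i_1,\dots,i_{2m}$ are pairwise distinct. Then
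\begin{equation}\label{Pisier}
\Big\|\sum_id_i\Big\|_{2m}\le3\pi m\max\Big\{\Big\|\sum_iE_{i1}\otimes d_i\Big\|_{2m},\ \Big\|\sum_iE_{1i}\otimes d_i\Big\|_{2m}\Big\}.
\end{equation}

\section{Schur multipliers attached to the highest point of a path}\label{S3}

In Sections \ref{S3}--\ref{S5} we fix $2<p<\infty$ and an integer $m\ge p/2$.

\subsection{A criterion for boundedness}
Let $\Sigma\subseteq G\times G$. Suppose that to each matrix $Y$ supported in $\Sigma$ we have assigned, linearly, a family $(Y_w)$ indexed by words of length $\ell$, with $\sum_w\|Y_w\|_2^2=\|Y\|_2^2$. We write $L(Y)$ and $H_c(Y)$ for the operators associated with this family.

\begin{proposition}\label{crit}
There is $\eta=\eta(p,m,\ell)\in(0,1)$ with the following property. Let $C,R\ge1$. For $k$ in a subset of $\{0,\dots,\ell\}$, let $\Theta_k'$ and $\Theta_k''$ be functions supported in $\Sigma$ and bounded by $1$, where the $\Theta_k'$ have disjoint supports. Assume that for all matrices $X$:
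\begin{enumerate}[(a)]
\item $\|H_k(\Theta_k'\circ X)\|_\infty\le\sqrt R\,\|X\|_\infty$. Also $\|H_c(\Theta_k'\circ X)\|_\infty$ for $c\ne k$, and $\|H_c(\Theta_k''\circ X)\|_\infty$ for all $c$, are at most $\eta\sqrt R\,\|X\|_\infty$.
\item For $\Theta=\sum_k\Theta_k'$ and for each $\Theta=\Theta_k''$,
\[
\|\Theta\circ X\|_{2m}\le C\big(\|L(\Theta\circ X)\|_{2m}+\eta R^{\gamma(2m)}\|X\|_{2m}\big).
\]
\end{enumerate}
Then $\|\sum_k(\Theta_k'+\Theta_k'')\circ X\|_p\le5CR^{\gamma(p)}\|X\|_p$ for all matrices $X$.
\end{proposition}

\begin{proof}
Put $\eta'=(\ell+1)\eta\le1$, $\gamma=\gamma(2m)$ and $Z_k(X)=L(\Theta_k'\circ X)$. Lemma \ref{free} gives $\|Z_k(X)\|_\infty\le2\sqrt R\|X\|_\infty$. Disjointness of the supports gives $\sum_k\|Z_k(X)\|_2^2\le\|X\|_2^2$. By interpolation,
\begin{equation}\label{diag}
\sum_k\|Z_k(X)\|_{2m}^{2m}\le(2R^{\gamma}\|X\|_{2m})^{2m}.
\end{equation}

Next we interpolate (a) with the bound $\|H_c(\Theta_k'\circ X)\|_2\le\|X\|_2$. This yields $\|H_c(\Theta'_k\circ X)\|_4^2\le\sqrt R\|X\|_4^2$, with an extra factor $\eta$ if $c\neq k$. For $k\ne l$, Lemma \ref{free} therefore gives
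\[
\|Z_k(X)Z_l(X')^*\|_2\le\sqrt{\eta'R}\,\|X\|_4\|X'\|_4 .
\]
The same product has operator norm at most $4R\|X\|_\infty\|X'\|_\infty$. Bilinear interpolation gives
\[
\|Z_k(X)Z_l(X)^*\|_m\le4(\eta')^{1/m}R^{2\gamma}\|X\|_{2m}^2,
\]
and the same bound holds for $Z_k(X)^*Z_l(X)$.

Expand $\|\sum_kZ_k(X)\|_{2m}^{2m}$. Every term not counted in \eqref{diag} has two neighbouring factors with different indices. By H\"older's inequality,
\[
\Big\|\sum_kZ_k(X)\Big\|_{2m}^{2m}\le\big(1+(\ell+1)^{2m}(\eta')^{1/m}\big)(2R^\gamma\|X\|_{2m})^{2m}\le(3R^\gamma\|X\|_{2m})^{2m}
\]
if $\eta$ is small. By (b), multiplication by $\sum_k\Theta_k'$ has norm at most $4CR^\gamma$ on $S_{2m}$. It is contractive on $S_2$, so its norm on $S_p$ is at most $4CR^{\gamma(p)}$.

Finally, $X\mapsto L(\Theta_k''\circ X)$ has norm at most $\eta'\sqrt R$ at the exponent $\infty$ and at most $1$ at the exponent $2$. By interpolation and (b), $\Theta_k''$ has norm at most $2C(\eta'\sqrt R)^{2\gamma}$ on $S_{2m}$. Hence its norm on $S_p$ is at most $2C(\eta'\sqrt R)^{2\gamma(p)}$. For small $\eta$ the sum of these norms over $k$ is at most $CR^{\gamma(p)}$.
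\end{proof}

\subsection{A height function}

\begin{lemma}\label{height}
Let $G$ be a non-amenable group which is discrete or a connected unimodular Lie group, and let $0<\delta\le\frac12$. There are $f:G\to(0,\infty)$ and a finite family $(g_a)_{a\in\Z_{q_0}}$ in $G$ such that
\[
\frac1{q_0}\sum_af(g_as)\le\delta f(s),\qquad\frac1{q_0}\sum_af(g_a^{-1}s)\le\delta f(s),\qquad s\in G.
\]
Moreover $f(xs)/f(s)\to1$ uniformly in $s$ as $x\to e$.
\end{lemma}

\begin{proof}
In the discrete case it suffices to construct $f$ on a finitely generated non-amenable subgroup and to copy it to the right cosets. So in both cases we may take a symmetric probability density $\mu\in C_c(G)$ with $\mu(e)>0$ whose support generates $G$. By Kesten's criterion \cite{Kes,BC} we have $\|\lambda(\mu)\|<1$. After passing to a convolution power we may assume that $\|\lambda(\mu)\|\le\delta/4$. Put
\[
f=\sum_{k\ge1}(2/\delta)^k\mu^{*k}.
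\]
The series converges because $\|\mu^{*k}\|_\infty\le\|\mu\|_2^2\|\lambda(\mu)\|^{k-2}$ for $k\ge2$. We have $f>0$ and $\mu*f\le\frac\delta2f$.

The function $\mu^{*2}$ is bounded below on a neighbourhood of the support of $\mu$. Hence $|\mu(xs)-\mu(s)|\le o(1)\mu^{*2}(s)$ as $x\to e$, uniformly in $s$. Convolving on the right gives $|f(xs)-f(s)|\le o(1)f(s)$.

It follows that the functions $g\mapsto f(g^{\pm1}s)/f(s)$, $s\in G$, are uniformly bounded and equicontinuous on the support of $\mu$. Their $\mu$-integrals are at most $\delta/2$. Approximate $\mu$, uniformly on these functions, by an average of point masses.
\end{proof}

Fix $D\ge1$ and a multiple $q\ge25$ of $q_0$. Put $A=\Z_q$ and $W=A^D$. For $a\in A$ put $g_a=g_{a\bmod q_0}$, and for a word $u$ let $g_u$ be the product of the corresponding elements. Let $\bar w$ be the reduction of $w$ modulo $q_0$.

A pair $(w,t)\in W\times G$ determines a path $t_j=g_{w_{j+1}}\cdots g_{w_D}t$, $0\le j\le D$. Put $\chi_k(w,t)=1$ if $f(t_j)<f(t_k)$ for all $j\ne k$, and $\chi_k(w,t)=0$ otherwise. This depends on $w$ only through $\bar w$, and $\sum_k\chi_k\le1$.

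Now fix $k$ and $z\in G$, write $w=uv$ with $u\in A^k$, and consider the path with $t_k=z$. Its points $t_j$ depend only on $u$ for $j<k$, and only on $v$ for $j>k$. Define
\begin{align*}
\cU_z&=\{u: f(t_j)\ge f(z)/4\text{ for some }j<k\},\\
\cV_z&=\{v: f(t_j)\ge f(z)/4\text{ for some }j>k\}.
\end{align*}
The average of $f(t_j)$ over all words is at most $\delta^{|j-k|}f(z)$. By Markov's inequality, $\cU_z$ and $\cV_z$ have density at most $8\delta$.

\subsection{The basic symbols}
Let $\widehat W$ be the dual of the abelian group $W$. For $w=uv$ with $u\in A^k$, let $u0,0v\in W$ be obtained by padding with zeros. Put
\[
\psi_k(\alpha,w,\beta)=\overline{\alpha(0v)}\,\beta(u0),\qquad\alpha,\beta\in\widehat W .
\]
The vectors $\xi_w(\alpha)=q^{-D/2}\alpha(w)$ form an orthonormal basis of $\ell_2(\widehat W)$, and
\begin{equation}\label{move}
\psi_k(\cdot,w,\cdot)\circ\xi_w\xi_w^*=\xi_{u0}\,\xi_{0v}^* .
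\end{equation}

\begin{lemma}\label{block}
Let $\kappa_w(x,y)$, $w\in W$, be symbols which depend on $w$ only through $\bar w$ and satisfy $\|\kappa_w\|_\fac\le B$. For $0\le c\le D$ put
\[
\Xi\big((\alpha,u,x),(\beta,v,y)\big)=\psi_k(\alpha,uv,\beta)\kappa_{uv}(x,y),\qquad u\in A^c,\ v\in A^{D-c}.
\]
\begin{enumerate}[(i)]
\item If $c=k$, then $\|\Xi\|_\fac\le Bq^{D/2}$. If $u$ or $v$ is restricted to a set of density at most $8\delta$, the bound improves by the factor $\sqrt{8\delta}$.
\item If $c\ne k$, then $\|\Xi\|_\fac\le q_0^Dq^{-1/2}Bq^{D/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $\kappa_w(x,y)=\langle\zeta_w(x),\zeta'_w(y)\rangle$ with vectors of norm at most $\sqrt B$, and use a direct sum of Hilbert spaces indexed by $W$. To the row $(\alpha,u,x)$ assign the vector with components $\overline{\alpha(0v')}\zeta_{uv'}(x)$ at the indices $uv'$. To the column $(\beta,v,y)$ assign the vector with components $\overline{\beta(u'0)}\zeta'_{u'v}(y)$ at the indices $u'v$. Their inner product is $\Xi$. Their squared norms are at most $B$ times the number of allowed $v'$ and $u'$ respectively.

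(ii) Summing over the values of $\bar w$ shows that the factor $\kappa_{uv}(x,y)$ has norm at most $q_0^DB$. The symbol $\psi_k$ is the product of the $D$ factors $\beta_j(w_j)$, $j\le k$, and $\overline{\alpha_j(w_j)}$, $j>k$. Each has norm at most $\sqrt q$. Those with $\min(c,k)<j\le\max(c,k)$ depend on the row alone or on the column alone, and so have norm $1$.
\end{proof}

Given $\eta$, we will always choose $\delta$ and then $q$ such that
\begin{equation}\label{param}
2\sqrt{8\delta}\le\eta,\qquad q_0^Dq^{-1/2}\le\eta .
\end{equation}

\section{Discrete groups: failure of transference from Schur to Fourier multipliers}\label{S4}

\begin{theorem}\label{discrete}
Let $G$ be a non-amenable discrete group and let $2<p<\infty$. For every $D\ge1$ there is a finitely supported $\phi\ne0$ with $\|\phi\|_F\ge c_pD^{1/p}\|\phi\|_S$. Here $c_p>0$ depends only on $p$.
\end{theorem}

\subsection{Construction of the symbol}
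Take $\eta$ from Proposition \ref{crit} with $\ell=D$, and use the data of Section \ref{S3} subject to \eqref{param}. Regard $W$ as a subset of the free group $F$ on $D$ copies of $A$. By residual finiteness there is a homomorphism $\sigma$ from $F$ to a finite group $Q$ whose kernel contains no non-trivial word of length at most $2mD$. Put
\[
R=q^DJ,\qquad I=Q\times\widehat W\times\Z_J,
\]
where the integer $J$ is so large that
\begin{equation}\label{J}
2|I|^{1/2-1/m}=2(|Q|R)^{1/2-1/m}\le\eta R^{\gamma(2m)} .
\end{equation}
For $w\in W$ let $\cE_w\subseteq I\times I$ consist of all pairs
\[
i=(\sigma(w)y,\alpha,\alpha'),\qquad j=(y,\beta,\beta').
\]
These sets are disjoint. Let $\cE$ be their union.

\begin{lemma}\label{labels}
There are $a_i,b_j\in G$, $i,j\in I$, such that the elements $c_{ij}=a_ig_wb_j$, $(i,j)\in\cE_w$, have the following properties.
\begin{enumerate}[(i)]
\item The $c_{ij}$, $(i,j)\in\cE$, are pairwise distinct.
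\item $c_{i_1j_1}^{-1}c_{i_2j_2}\cdots c_{i_{2m-1}j_{2m-1}}^{-1}c_{i_{2m}j_{2m}}\ne e$ if the $i$'s are pairwise distinct or the $j$'s are pairwise distinct.
\item $c_{ij}c_{ij'}^{-1}c_{i'j'}c_{i'j}^{-1}\ne e$ if $i\ne i'$ and $j\ne j'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_0$ be the normal subgroup of elements with finite conjugacy class. Each of its finitely generated subgroups has a centre of finite index. So $G_0$ is amenable, and hence has infinite index.

Let $K$ be large, and let $\Omega$ consist of $K$ elements in different cosets of $G_0$. Consider the finitely many elements $g_w^{-1}a^{-1}a'g_{w'}\notin G_0$ with $a,a'\in\Omega$ and $w,w'\in W$. Their centralizers have infinite index. No group is a finite union of cosets of subgroups of infinite index \cite{Neu}. We can thus choose a set $\Omega'$ of $K$ elements, no two of which lie in the same right coset of one of these centralizers.

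Choose the $a_i\in\Omega$ and $b_j\in\Omega'$ independently and uniformly. In each relation excluded by (i) or (ii) one of these variables occurs exactly once. Such a relation has probability at most $1/K$. A relation excluded by (iii) has the form
\[
(b_jb_{j'}^{-1})\,x\,(b_jb_{j'}^{-1})^{-1}=x',\qquad x=g_{w_2}^{-1}a_i^{-1}a_{i'}g_{w_3},\quad x'=g_{w_1}^{-1}a_i^{-1}a_{i'}g_{w_4},
\]
with $w_1,\dots,w_4\in W$. The probability that $x'\in G_0$ is at most $1/K$. Given all variables except $b_j$, the solutions $b_j$ lie in one right coset of the centralizer of $x'$. So this relation has probability at most $2/K$. The number of relations does not depend on $K$, and the lemma follows.
\end{proof}

Put $h(\alpha',\beta')=e^{2\pi\mathrm i\alpha'\beta'/J}$. Define $\phi=\sum_{k=0}^D\phi_k$, where
\[
\phi_k(c_{ij})=\psi_k(\alpha,w,\beta)\,h(\alpha',\beta'),\qquad(i,j)\in\cE_w,
\]
and $\phi_k$ vanishes elsewhere. Theorem \ref{discrete} follows from the next two propositions.

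\subsection{The Fourier multiplier}

\begin{proposition}\label{lower}
$\|\phi\|_F\ge\frac12(D+1)^{1/p}R^{\gamma(p)}$.
\end{proposition}

\begin{proof}
Put $U_w=\lambda_Q(\sigma(w))\otimes\lambda(g_w)$, so that $U_{uv}=U_uU_v$. Up to the order of the tensor factors,
\[
x_0=\sum_wU_w\otimes\xi_w\xi_w^*\otimes J^{-1/2}\overline h
\]
is a unitary in $B(\ell_2(I))\otimes\cL G$. So is
\begin{equation}\label{test}
x=\diag(\lambda(a_i))\,x_0\,\diag(\lambda(b_j)).
\end{equation}
Thus $\|x\|_p=(|Q|R)^{1/p}$. The $(i,j)$ entry of $x$ is a multiple of $\lambda(c_{ij})$ for $(i,j)\in\cE$, and is zero otherwise. Let $\iota\in\ell_2(\Z_J)$ be the constant unit vector. By \eqref{move}, removing the two diagonal unitaries from $T_{\phi_k}(x)$ leaves $\sqrt R\,V_k(V_k')^*$, where
\[
V_k=q^{-k/2}\sum_{u\in A^k}U_u\otimes\xi_{u0}\otimes\iota,\qquad V_k'=q^{-(D-k)/2}\sum_{v\in A^{D-k}}U_v^*\otimes\xi_{0v}\otimes\iota .
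\]
These are isometries. Counting common basis vectors shows that $V_k^*V_l$ and $(V_k')^*V_l'$ have norm at most $q^{-|k-l|/2}$. Since $q\ge25$, the rows $V=[V_0\cdots V_D]$ and $V'=[V_0'\cdots V_D']$ satisfy $V^*V\ge\frac12$ and $(V')^*V'\ge\frac12$. Therefore
\[
\|T_\phi(x)\|_p=\sqrt R\,\|V(V')^*\|_p\ge\tfrac12\sqrt R\,\big((D+1)|Q|\big)^{1/p}.\qedhere
\]
\end{proof}

\subsection{The Schur multiplier}

\begin{proposition}\label{upper}
$\|\phi\|_S\le5(3\pi m)^2R^{\gamma(p)}$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of $(s,t)$ such that $st^{-1}$ is one of the $c_{ij}$. For $Y$ supported in $\Sigma$, let $Y_{ij}$ be its part on $\{st^{-1}=c_{ij}\}$, and put
\[
Y_w=\sum_{(i,j)\in\cE_w}E_{ij}\otimes\lambda(a_i)^*Y_{ij}\lambda(b_j)^* .
\]
Then $\sum_w\|Y_w\|_2^2=\|Y\|_2^2$. If $st^{-1}=c_{ij}$ and $(i,j)\in\cE_w$, put
\[
\Theta_k'(s,t)=\phi_k(st^{-1})\chi_k(w,b_jt).
\]
Let $\Theta_k'$ vanish outside $\Sigma$, and put $\Theta_k''=\widetilde{\phi_k}-\Theta_k'$. The $\Theta_k'$ have disjoint supports. We verify the hypotheses of Proposition \ref{crit} with $C=(3\pi m)^2$.

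\emph{Condition (a).} The matrix $H_c(Y)$ is a direct sum of blocks indexed by $(y,z)\in Q\times G$. Such a block has rows $(\alpha,u,\alpha')$ and columns $(\beta,v,\beta')$. Its entries are
\begin{equation}\label{blocks}
Y\big(a_ig_uz,\ b_j^{-1}g_v^{-1}z\big),\qquad i=(\sigma(u)y,\alpha,\alpha'),\quad j=(\sigma(v)^{-1}y,\beta,\beta').
\end{equation}
By the choice of $\sigma$ and Lemma \ref{labels}(i), different rows give different elements $a_ig_uz$, and likewise for the columns. So each block is a submatrix of $Y$.

For $Y=\Theta_k'\circ X$ the block is therefore a submatrix of $X$ multiplied by a symbol as in Lemma \ref{block}, with $\kappa_w=\chi_k(w,g_v^{-1}z)h$ and $B=\sqrt J$. For $\Theta_k''$ one replaces $\chi_k$ by $1-\chi_k$. When $c=k$, the latter symbol vanishes unless $u\in\cU_z$ or $v\in\cV_z$. Now (a) follows from Lemma \ref{block} and \eqref{param}.

\emph{Condition (b).} Let $Y=\Theta\circ X$, where $\Theta$ is supported in $\Sigma$ and $|\Theta|\le1$. The trace of an alternating product of the $Y_{ij}$ vanishes unless the corresponding product of the $c_{ij}$ equals $e$. By Lemma \ref{labels}(ii) we may apply \eqref{Pisier}, first in the index $i$ and then in the index $j$. It follows that $\|Y\|_{2m}$ is at most $C$ times the largest $S_{2m}$-norm of
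\[
\sum E_{ij}\otimes Y_{ij},\qquad\sum E_{(i,j),1}\otimes Y_{ij},\qquad\sum E_{1,(i,j)}\otimes Y_{ij},\qquad Z=\sum E_{ji}\otimes Y_{ij}.
\]

The first matrix has the same norm as $\sum_wY_w$. The trace of $Y_{w_1}^*Y_{w_2}\cdots Y_{w_{2m}}$ vanishes unless $\sigma(w_1^{-1}w_2\cdots w_{2m})=e$, that is, unless this word is trivial in $F$. Hence $\|\sum_wY_w\|_{2m}=\|L(Y)\|_{2m}$.

The operator $\sum Y_{ij}^*Y_{ij}$ is dominated by the block diagonal part of $X^*X$. So the second matrix has $S_r$-norm at most $\|X\|_r$ for all $2\le r\le\infty$. By symmetry the same holds for the third.

Each of the $|I|$ block rows of $Z$ is a part of the third matrix, so $\|Z\|_\infty\le|I|^{1/2}\|X\|_\infty$. Furthermore
\[
\|Z\|_4^4=\sum\Tr\big(Y_{ij}Y_{ij'}^*Y_{i'j'}Y_{i'j}^*\big).
\]
By Lemma \ref{labels}(iii) only terms with $i=i'$ or $j=j'$ survive, and these are non-negative. Therefore
\[
\|Z\|_4^4\le\Big\|\sum Y_{ij}^*Y_{ij}\Big\|_2^2+\Big\|\sum Y_{ij}Y_{ij}^*\Big\|_2^2\le2\|X\|_4^4 .
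\]
Interpolating the linear map $X\mapsto Z$ gives $\|Z\|_{2m}\le2|I|^{1/2-1/m}\|X\|_{2m}$. By \eqref{J}, each of the last three matrices has norm at most $\eta R^{\gamma(2m)}\|X\|_{2m}$. This proves (b).
\end{proof}

\section{Connected groups}\label{S5}

If $G$ is not discrete, then the unitary \eqref{test} does not lie in $L_p$. We have to smooth it at a small scale, and $\phi_k$ has to adapt this smoothing to the cut $k$.

\begin{theorem}\label{connected}
Let $G$ be a non-amenable connected unimodular Lie group of dimension $d$, and let $2<p<\infty$. For every $D\ge1$ there is $0\neq\phi\in C_c^\infty(G)$ with $\|\phi\|_F\ge c_dD^{1/p}\|\phi\|_S$. Here $c_d>0$ depends only on $d$.
\end{theorem}

Identify the Lie algebra with $\R^d$ and let $\B$ be its closed unit ball. Normalize the Haar measure so that $\exp$ has Jacobian $1$ at the origin. Constants implicit in $\lesssim$ depend only on $d$. Take $\eta$ from Proposition \ref{crit} with $\ell=D+2$. Fix $\delta$ as in \eqref{param}, and take $f$ and $(g_a)$ from Lemma \ref{height}.

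\subsection{Construction of the symbol}
For words $u$ of length at most $D$, the matrices $S_u=\Ad(g_u)$ have determinant $1$ and depend only on $\bar u$. Choose $\rho$ such that all the ellipsoids $\B_u=\rho S_u\B$ contain $\sqrt d\,\B$. Then choose an integer $J$ larger than their diameters. Put $\cZ=\{0,\dots,J-1\}^d$, which we also regard as the group $\Z_J^d$.

Let $\cN_u\subseteq\cZ$ be maximal such that the differences in $\R^d$ of its distinct elements lie outside $\B_u$. For $l\in\cZ$ choose $\nu_u(l)\in\cN_u$ with $l-\nu_u(l)\in\B_u$. We make these choices depend only on $\bar u$. Comparing volumes gives
\[
\#(\B_u\cap\Z^d)\lesssim\rho^d,\qquad\#\cN_u\lesssim(J/\rho)^d .
\]

Fix an even smooth function $\varphi_0\ge0$ supported in $\frac15\B$ with $\|\varphi_0\|_2=1$, and put $\varphi=\varphi_0*\varphi_0$. For $\alpha',\beta'\in\widehat\cZ$ and $\theta\in\R^d$ define
\[
\Lambda_u(\alpha',\theta,\beta')=\sum_{l\in\cZ}\varphi(\theta-l)\,\overline{\alpha'(l-\nu_u(l))}\,\beta'(l).
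\]
Then $|\Lambda_u|\le1$. Moreover $\Lambda_u(\alpha',\theta_1-\theta_2,\beta')$ is the inner product in $\ell_2(\B_u\cap\Z^d)\otimes L_2(\R^d)$ of
\[
\sum_{l\in\B_u\cap\Z^d}\overline{\alpha'(l)}\,\delta_l\otimes\varphi_0(\theta_1-\cdot)\quad\text{and}\quad\sum_{l\in\cZ}\overline{\beta'(l)}\,\delta_{l-\nu_u(l)}\otimes\varphi_0(\cdot-\theta_2-l).
\]
So as a symbol in $(\alpha',\theta_1)$ and $(\beta',\theta_2)$ it has norm at most $B$, where $1\le B\lesssim(\rho J)^{d/2}$.

Now choose $q$ such that \eqref{param} holds and $q_0^DJ^{2d}\le\eta q^{D/2}$. Put $I=\widehat W\times\widehat\cZ$. We use words $\omega=(i,w,j)\in I\times A^D\times I$ in the free group $F$ on these $D+2$ alphabets.

The group $G$ is not solvable, so almost every finite tuple in $G$ generates a free group freely \cite{Eps}. Hence there is an injective homomorphism $\pi:F\to G$ which sends the letters of both copies of $I$ arbitrarily close to $e$, and every copy of $a\in A$ arbitrarily close to $g_a$. Write $\pi(\omega)=a_i\pi(w)b_j$. Below, $\pi$ is first taken sufficiently close to these limiting values, and then $\epsilon>0$ is taken sufficiently small.

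The sets $C_\omega=a_i\exp(\epsilon[-1,J]^d)\pi(w)b_j$ are pairwise disjoint. For $i=(\alpha,\alpha')$, $j=(\beta,\beta')$ and $w=uv$ with $u\in A^k$, define $\phi_k$ on $C_\omega$ by
\[
\phi_k\big(a_i\exp(\epsilon\theta)\pi(w)b_j\big)=\psi_k(\alpha,w,\beta)\Lambda_u(\alpha',\theta,\beta').
\]
Let $\phi_k$ vanish elsewhere, and put $\phi=\sum_{k=0}^D\phi_k\in C_c^\infty(G)$. This function lies in the Fourier algebra, so $\|\phi\|_F<\infty$. Theorem \ref{connected} follows from the next two propositions.

\subsection{The Schur multiplier}

\begin{proposition}
$\|\phi\|_S\lesssim(q^D\rho^dJ^d)^{\gamma(p)}$.
\end{proposition}

\begin{proof}
Let $\Sigma=\{(s,t):st^{-1}\in\bigcup_\omega C_\omega\}$, and let $Y_\omega$ be the part of $Y$ on $\{st^{-1}\in C_\omega\}$. On this set put $\Theta_k'(s,t)=\phi_k(st^{-1})\chi_k(w,t)$, and put $\Theta_k''=\widetilde{\phi_k}-\Theta_k'$. We apply Proposition \ref{crit}, with these two functions attached to the cut $k+1$ of $\omega$.

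Since $\pi$ is injective and $\epsilon$ is small, $C_{\omega_1}^{-1}C_{\omega_2}\cdots C_{\omega_{2m}}$ contains $e$ only if $\omega_1^{-1}\omega_2\cdots\omega_{2m}$ is trivial. Hence $\|Y\|_{2m}=\|L(Y)\|_{2m}$, and (b) holds with $C=1$.

For (a), fix a cut $\omega=\omega'\omega''$. Let $H$ be the corresponding matrix $H_c(\Theta\circ X)$, where $\Theta$ is $\Theta_k'$ or $\Theta_k''$. It has rows $(\omega',s)$ and columns $(\omega'',t)$. Put $s'=\pi(\omega')^{-1}s$ and $t'=\pi(\omega'')t$. At a non-zero entry we have $s'(t')^{-1}\in V:=\exp(\epsilon K\B)$, for a constant $K$ independent of $\pi$ and $\epsilon$.

Let $\Pi_z$ and $\Pi_z'$ project onto the rows with $s'\in V^2z$ and the columns with $t'\in Vz$. Then
\[
H=\frac1{|V|}\int_G\Pi_zH\Pi_z'\,dz,\qquad\int_G\Pi_z\,dz=|V^2|,\qquad\int_G\Pi_z'\,dz=|V| .
\]
Since $|V^2|\le3^d|V|$, the Cauchy-Schwarz inequality gives
\[
\|H\|_\infty\le3^{d/2}\sup_z\|\Pi_zH\Pi_z'\|_\infty .
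\]

In the block $\Pi_zH\Pi_z'$ the point $s$ determines $\omega'$ and the point $t$ determines $\omega''$, because $\epsilon$ is small. So the block is a submatrix of $X$ multiplied by a symbol. Write $s'=\exp(\epsilon\theta_1)z$ and $t'=\exp(\epsilon\theta_2)z$ with $\theta_1,\theta_2\in3K\B$. The symbol is $\psi_k(\alpha,w,\beta)\Lambda_u(\alpha',\theta,\beta')$ times $\chi_k(w,t)$ or $1-\chi_k(w,t)$, where $u$ consists of the first $k$ letters of $w$ and
\[
\theta=\Ad\big(a_i^{-1}\pi(\omega')\big)\,\epsilon^{-1}\log\big(\exp(\epsilon\theta_1)\exp(-\epsilon\theta_2)\big).
\]
As $\pi$ tends to its limiting values and $\epsilon\to0$, this function tends to $S_{u'}(\theta_1-\theta_2)$, with all derivatives and locally uniformly. Here $u'$ is the part of $w$ contained in $\omega'$.

The norm $\|\cdot\|_\fac$ of a smooth function of $(\theta_1,\theta_2)$ on a fixed ball is controlled by finitely many derivatives on a larger ball: multiply by a cutoff and expand in a Fourier series. There are only finitely many $\omega$, and for each of them $\chi_k(w,t)$ depends on the column alone. So we may replace $\theta$ by $S_{u'}(\theta_1-\theta_2)$, at the cost of an error in $\|\cdot\|_\fac$ that tends to zero uniformly in $z$.

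If $\omega'$ and $\omega''$ are non-empty, the resulting symbol is a restriction of one as in Lemma \ref{block}, with $x=(\alpha',\theta_1)$ and $y=(\beta',\theta_2,t)$. At the cut attached to $k$ its norm is at most $Bq^{D/2}$. At the other such cuts it is at most $\eta Bq^{D/2}$. If $\omega'$ or $\omega''$ is empty, then $\psi_k$ depends on the column alone or on the row alone. Summing over $(\bar w,\alpha',\beta')$ then bounds the norm by $q_0^DJ^{2d}B\le\eta Bq^{D/2}$.

It remains to treat $\Theta_k''$ at the cut attached to $k$. Compare the path $(t_j)$ of $(w,t)$ with the path $(z_j)$ that has the same letters and $z_k=z$. The elements $t_jz_j^{-1}$ are close to $e$, uniformly in $z$. So $\frac12\le f(t_j)/f(z_j)\le2$ by Lemma \ref{height}. Consequently $\chi_k(w,t)=0$ forces $u\in\cU_z$ or $v\in\cV_z$. Lemma \ref{block}(i) and \eqref{param} again give the bound $\eta Bq^{D/2}$.

Thus (a) holds with $\sqrt R=2\cdot3^{d/2}Bq^{D/2}$, where the factor $2$ absorbs the errors.
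\end{proof}

\subsection{The Fourier multiplier}

\begin{proposition}
$\|\phi\|_F\gtrsim(D+1)^{1/p}(q^D\rho^dJ^d)^{\gamma(p)}$.
\end{proposition}

\begin{proof}
For $l\in\cZ$ define $f_l\in C_c^\infty(G)$, supported near $e$, by $f_l(\exp\epsilon\theta)=\varphi(\theta-l)$. Let
\[
\xi_{w,l}(\alpha,\alpha')=J^{-d/2}\xi_w(\alpha)\alpha'(l).
\]
These vectors form an orthonormal basis of $\ell_2(I)$. Put
\[
x_0=\sum_{w,l}\xi_{w,l}\xi_{w,l}^*\otimes\lambda(f_l)\lambda(\pi(w)),
\]
and define $x$ by \eqref{test}. The Hausdorff-Young inequality $\|\lambda(f_l)\|_p\le\|f_l\|_{p'}$ of \cite{Kun} gives
\[
\|x\|_p\lesssim(q^DJ^d)^{1/p}\epsilon^{d/p'} .
\]
As in \eqref{move}, removing the diagonal unitaries from $T_\phi(x)$ leaves
\[
x_1=\sum_{k=0}^D\ \sum_{u\in A^k,\,v\in A^{D-k}}\ \sum_{l\in\cZ}\xi_{u0,\nu_u(l)}\,\xi_{0v,0}^*\otimes\lambda(f_l^2)\lambda(\pi(uv)).
\]

We estimate $\|x_1\|_p$ by duality. Let $O=\exp(3\epsilon\rho\B)$ and $\zeta=|O|^{-1}1_{O^2}*1_O$. Then $\zeta\ge0$, and $\zeta=1$ on $O$. Since $\|\lambda(\zeta)\|_1\lesssim1$ and $\|\lambda(\zeta)\|_2\lesssim(\epsilon\rho)^{d/2}$, we have $\|\lambda(\zeta)\|_{p'}\lesssim(\epsilon\rho)^{d/p}$. Put
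\begin{align*}
V_k&=q^{-k/2}\sum_{u\in A^k}\sum_{l\in\cN_u}\xi_{u0,l}\otimes\lambda\big(\exp(\epsilon l)\pi(u)\big),\\
V_k'&=q^{-(D-k)/2}\sum_{v\in A^{D-k}}\xi_{0v,0}\otimes\lambda(\pi(v))^*,
\end{align*}
and $y=q^{D/2}\sum_kV_k\lambda(\zeta)(V_k')^*$. Counting common basis vectors, as in Proposition \ref{lower}, gives $\|[V_0\cdots V_D]\|\lesssim(J/\rho)^{d/2}$ and $\|[V_0'\cdots V_D']\|\le2$. Hence
\[
\|y\|_{p'}\lesssim(D+1)^{1/p'}q^{D/2}(J/\rho)^{d/2}(\epsilon\rho)^{d/p}.
\]

In the basis $(\xi_{w,l})$, the entries of $x_1$ and $y$ are convolutions by non-negative functions. So all terms in the trace of $y^*x_1$ are non-negative. Pairing the term $(k,u,v,l)$ of $x_1$ with the term $(k,u,v,\nu_u(l))$ of $y$ gives
\[
\int_Gf_l(g)^2\,\zeta\big(\pi(u)^{-1}\exp(-\epsilon\nu_u(l))\,g\,\pi(u)\big)\,dg .
\]
On the support of $f_l$ we have $g=\exp(\epsilon\theta)$ with $S_u^{-1}(\theta-\nu_u(l))\in2\rho\B$. So the argument of $\zeta$ lies in $O$, and the integral is $\gtrsim\epsilon^d$. The trace of $y^*x_1$ is therefore $\gtrsim(D+1)q^DJ^d\epsilon^d$. Dividing by $\|x\|_p\|y\|_{p'}$ gives the claim.
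\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The implication (i)$\Rightarrow$(ii) is \cite[Theorem B]{CKV}, and (ii)$\Rightarrow$(iii) is clear. Suppose that $G$ is not amenable. By Lemma \ref{UB} it suffices to show that $\|\phi\|_F/\|\phi\|_S$ is unbounded on the compactly supported functions in the Fourier algebra. Replacing $\phi(s)$ by $\phi(s^{-1})$ exchanges $p$ and $p'$ in both norms, so we may assume that $p>2$. The discrete case is Theorem \ref{discrete}.

Let $G$ be almost connected. By the Gleason-Yamabe theorem \cite{MZ}, there is a compact normal subgroup $K$ such that $G/K$ is a Lie group with finitely many components. Its identity component is unimodular and non-amenable, so Theorem \ref{connected} applies to it. Extend the resulting symbols by zero to $G/K$ and pull them back to $G$. On finite sets these operations amount to taking block diagonal sums and repeating rows and columns, so they preserve $\|\cdot\|_S$. They do not decrease $\|\cdot\|_F$, since the original $L_p$-space embeds completely isometrically into the new one, intertwining the multipliers.
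\end{proof}

\section{Multilinear transference}\label{S6}

Let $G$ be discrete, and write $x=\sum_gx(g)\otimes\lambda(g)$ for elements of $M_N\otimes\cL G$. By duality, $\|\phi\|_F$ and $\|\phi\|_S$ are the norms of the forms
\begin{gather*}
\sum_{g_1\cdots g_{n+1}=e}\phi(g_1,\dots,g_n)\Tr\big(x_1(g_1)\cdots x_{n+1}(g_{n+1})\big),\\
\sum_{s_0,\dots,s_n}\widetilde\phi(s_0,\dots,s_n)\Tr\big(X_1(s_0,s_1)\cdots X_{n+1}(s_n,s_0)\big)
\end{gather*}
at the exponents $(p_1,\dots,p_n,p')$, for finitely supported inputs and arbitrary $N$. Regarding $\phi$ as a function on $\{g_1\cdots g_{n+1}=e\}$, we see that the problem is invariant under cyclic permutations of the exponents.

\subsection{The exceptional exponents}

\begin{proof}[Proof of Theorem \ref{B}(i)]
Given matrices $X_j$, put $x_j=\sum_{s,t}E_{st}\otimes X_j(s,t)\otimes\lambda(st^{-1})$. These elements have the same norms as the $X_j$, and the two forms take the same value. So $\|\phi\|_S\le\|\phi\|_F$ for all exponents.

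For the converse, first let the exponents be $(\infty,\dots,\infty,1)$. This case is known \cite{TT}. Indeed, each finite corner of the matrix of $T_\phi(x_1,\dots,x_n)$ is a corner of $M_{\widetilde\phi}$ applied to large finite corners of the $x_j$.

Now let the exponents be $(2,\infty,\dots,\infty,2)$. Let $X_1$ be the row of $x_1$ indexed by $e$, and let $X_{n+1}$ be the column of $x_{n+1}$ indexed by $e$. These have the same $L_2$-norms as $x_1$ and $x_{n+1}$. Let the other $X_j$ be large finite corners of the $x_j$. Then the two forms again take the same value, so $\|\phi\|_F\le\|\phi\|_S$.
\end{proof}

\subsection{The remaining exponents}
One case does not reduce to Theorem \ref{A}.

\begin{proposition}\label{four}
Let $G$ be a non-amenable discrete group, and consider the exponents $(\infty,2,\infty,2)$. For every $D\geq1$ there is a finitely supported symbol $\Phi$ with $\|\Phi\|_S\le2$ and $\|\Phi\|_F\ge D+1$.
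\end{proposition}

\begin{proof}
Use the construction of Section \ref{S4} with $m=2$, and take $\delta$ so small that $4(D+1)\sqrt{8\delta}\le1$. Put $Z_{k,l}=H_k(\widetilde{\phi_k}\circ X_l)$ and
\[
\Psi(X_1,\dots,X_4)=R^{-1}\sum_{k=0}^D\Tr\big(Z_{k,1}Z_{k,2}^*Z_{k,3}Z_{k,4}^*\big).
\]
Right translations permute the blocks \eqref{blocks}. Hence $\Psi$ is the Schur form of a finitely supported symbol $\Phi$, evaluated at $(X_1,X_2^*,X_3,X_4^*)$. The Fourier form of $\Phi$ is obtained by keeping only the blocks with $z=e$ and replacing $X_l(s,t)$ by $x_l(st^{-1})$.

Take all $x_l$ equal to the unitary $x$ of \eqref{test}. Each of the $(D+1)|Q|$ blocks then has entries $q^{-D}J^{-1/2}\alpha(u0)\overline{\beta(0v)}E_{ij}$. It has rank one and norm $\sqrt R$. So the form takes the value $(D+1)|Q|R$, whereas $\|x\|_\infty^2\|x\|_2^2=|Q|R$. Thus $\|\Phi\|_F\ge D+1$.

For the Schur bound, let the $X_l$ be normalized and fix $k$. Let $\Pi$ project onto the rows with $u\in\cU_z$ in all blocks, and let $\Pi'$ project onto the columns with $v\in\cV_z$. For $l=1,3$, Lemma \ref{block} gives
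\[
\|Z_{k,l}\|_\infty\le\sqrt R,\qquad\|\Pi Z_{k,l}\|_\infty,\ \|Z_{k,l}\Pi'\|_\infty\le\sqrt{8\delta R}.
\]
For $l=2,4$ we have $\|Z_{k,l}\|_2\le1$ and $\|(1-\Pi)Z_{k,l}(1-\Pi')\|_2\le\|\Theta_k'\circ X_l\|_2$.

Insert $1-\Pi'$ and $1-\Pi$ alternately between the four factors in the trace. Each insertion is next to $Z_{k,1}$ or $Z_{k,3}$, so it changes the trace by at most $\sqrt{8\delta}R$. Since the $\Theta_k'$ have disjoint supports,
\[
|\Psi|\le\sum_k\|\Theta_k'\circ X_2\|_2\|\Theta_k'\circ X_4\|_2+4(D+1)\sqrt{8\delta}\le2 .\qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{B}]
Transference holds for amenable groups by \cite[Theorem B]{Vos}. Let $G$ be non-amenable. By Lemma \ref{UB} it suffices to find symbols with finite norms for which the ratio of the two norms is unbounded.

Suppose first that some $p_i\notin\{1,2,\infty\}$, where $G$ is discrete or almost connected and unimodular. Take $\phi(g_1,\dots,g_n)=\phi^0(g_i)$, with $\phi^0$ one of the compactly supported symbols in the proof of Theorem \ref{A} at the exponent $p_i$. Then
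\[
T_\phi(x_1,\dots,x_n)=x_1\cdots T_{\phi^0}(x_i)\cdots x_n,
\]
and similarly for the Schur multiplier. By H\"older's inequality, $\|\phi\|_S\le\|\phi^0\|_S$ and $\|\phi\|_F<\infty$. By polar decomposition, every element of $L_{p_i'}$ is a product $x_{i+1}\cdots x_{n+1}x_1\cdots x_{i-1}$ for which H\"older's inequality is an equality. The factors in $L_\infty$ can be approximated from the $C^*$-algebra by Kaplansky's density theorem. Hence $\|\phi\|_F\ge\|\phi^0\|_F$, and the ratio is unbounded.

In the remaining case $G$ is discrete and all $p_i$ lie in $\{1,2,\infty\}$. As the exponents are not exceptional, they consist cyclically of two $2$'s separated by two non-empty runs of $\infty$'s. Take the symbol of Proposition \ref{four} as a function of the products of the group variables over each run. The resulting forms are those of Proposition \ref{four}, evaluated on the products of the corresponding inputs. Their norms are unchanged, so the ratio is again unbounded.
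\end{proof}

\end{document}
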